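\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\newtheorem*{thmm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Infections with different speeds on transitive graphs]{Coexistence of two infections with different speeds on transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the two-type Richardson model, two infections compete for the vertices of a graph, one being $\lambda$ times faster than the other. H\"aggstr\"om and Pemantle conjectured that on $\Z^d$ they cannot both grow forever when $\lambda>1$. We ask which vertex-transitive graphs allow both to grow forever, with probability tending to one as the sources move apart. We prove that this happens for every $\lambda$ if and only if all asymptotic cones of the graph have cut points. It happens for some $\lambda>1$ on every transitive graph of exponential growth, amenable or not, and for no $\lambda>1$ on one-ended Cayley graphs of polynomial growth. In particular, both questions are settled for all linear groups and all solvable groups.
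\end{abstract}

\maketitle

\section{Introduction}

The two-type Richardson model describes two species that grow by first passage percolation and compete for the same territory. It was introduced by H\"aggstr\"om and Pemantle \cite{HP1}. See \cite{ADH,DH2} for surveys.

Here is the definition. Throughout, $X$ is an infinite, connected, simple, vertex-transitive graph of finite degree $\Delta$, with graph metric $d$. Its edges carry independent exponential weights $\omega(e)$ of mean $1$. Fix $\lambda\geq 1$ and two distinct vertices $o$ and $u$. At time $0$, the vertex $o$ receives the \emph{slow} infection and $u$ receives the \emph{fast} one. The slow infection crosses an edge $e$ in time $\omega(e)$, and the fast one in time $\omega(e)/\lambda$. Each vertex keeps the first infection that reaches it, and transmits only that one. An edge matters only to the endpoint which is infected first, so this is the usual Markov process with infection rates $1$ and $\lambda$.

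The basic question is whether both infections can occupy infinitely many vertices. On $\Z^d$, $d\geq2$, this has positive probability when $\lambda=1$ \cite{HP1,GM,Ho}. H\"aggstr\"om and Pemantle conjectured that the probability is zero for all $\lambda>1$, and proved it for all but countably many $\lambda$ \cite{HP2}.

The answer depends on the geometry. In Euclidean space, a fast species with some room can spiral around the slow one and enclose it. In a tree there is no way around. Benjamini \cite{B} observed that, in a deterministic version of the model, hyperbolicity is enough for the slow species to survive. Candellero and Stauffer \cite{CS} proved coexistence at all speeds on non-amenable hyperbolic graphs for a related random model, in which the second type starts from dormant seeds. Deijfen and H\"aggstr\"om \cite{DH1} showed that on non-transitive graphs the set of $\lambda$ allowing coexistence can be quite irregular. These works leave open the problem of deciding which transitive graphs allow coexistence at unequal speeds, and whether the relevant property is negative curvature, non-amenability, or something else. We address it in the following form, which discards accidents near the sources.

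\begin{defn}
We say that $X$ has \emph{coexistence at $\lambda$} if the probability that both infections occupy infinite sets tends to $1$ as $d(o,u)\to\infty$. We say that $X$ has \emph{exclusion at $\lambda$} if the probability that the slow infection occupies an infinite set tends to $0$ as $d(o,u)\to\infty$.
\end{defn}

An asymptotic cone of $X$ is an ultralimit of the pointed spaces $(X,d/r_n,o)$, where $r_n\to\infty$. It is a homogeneous geodesic metric space.

\begin{defn}[Dru\c{t}u and Sapir \cite{DS}]
The graph $X$ is \emph{constricted} if each of its asymptotic cones has a cut point.
\end{defn}

\begin{rem}
A transitive graph containing a Morse quasi-geodesic is constricted \cite[Proposition 3.24]{DMS}. This covers infinite hyperbolic groups, relatively hyperbolic groups and mapping class groups. Products of two infinite groups are not constricted. Neither are solvable groups that are not virtually cyclic \cite{DS}, nor $SL_3(\Z)$ \cite{DMS}.
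\end{rem}

\begin{thm}\label{thm:all}
If $X$ is constricted, then it has coexistence at every $\lambda\geq1$. Otherwise, it has exclusion at every sufficiently large $\lambda$.
\end{thm}

So coexistence at all speeds is invariant under quasi-isometries of transitive graphs. For speeds that are close to each other, curvature and amenability turn out to be irrelevant.

\begin{thm}\label{thm:exp}
If $X$ has exponential growth, then there exists $\lambda_0>1$ such that $X$ has coexistence at every $\lambda\in[1,\lambda_0]$.
\end{thm}

Thus the analogue of the H\"aggstr\"om--Pemantle conjecture is false on every transitive graph of exponential growth. This includes amenable graphs with linear divergence, such as Cayley graphs of the lamplighter group or of $BS(1,2)$.

\begin{thm}\label{thm:poly}
If $X$ is a Cayley graph of a virtually nilpotent group which is not virtually cyclic, then it has exclusion at every $\lambda>1$.
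\end{thm}

Together with Gromov's theorem on groups of polynomial growth, these results give a trichotomy.

\begin{cor}
Let $X$ be a Cayley graph of an infinite finitely generated group $G$ of polynomial or exponential growth. Exactly one of the following holds.
\begin{enumerate}
\item $G$ is virtually nilpotent but not virtually cyclic, and $X$ has exclusion at every $\lambda>1$.
\item $G$ has exponential growth and is not constricted. Then $X$ has coexistence for $\lambda$ close to $1$, and exclusion for $\lambda$ large.
\item $G$ is constricted, and $X$ has coexistence at every $\lambda$.
\end{enumerate}
\end{cor}

By the theorems of Milnor, Wolf and Tits, the corollary applies to all solvable groups and all linear groups. Note that Theorem \ref{thm:poly} is about distant sources. It does not decide the conjecture on $\Z^d$, where the sources are fixed.

Our starting point is the argument by which Benjamini and Tessera \cite{BT2} found bi-infinite geodesics in first passage percolation along a Morse geodesic. By a counting argument, the random weights distort lengths by a bounded factor at large scales, simultaneously for all the relevant paths. Going around a bottleneck costs more than any bounded factor, so efficient paths must go through it. A difference of speeds is one more bounded factor. We apply this at all scales, to a chain of bottlenecks each of which guards the next, and obtain the first half of Theorem \ref{thm:all}. The second half shows that nothing else can protect against all speeds.

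In Theorem \ref{thm:exp} there may be no bottleneck. The slow infection then escapes along a geodesic which is unusually fast, and which the other infection is unlikely to find among the exponentially many available. We select it by a change of measure along a spine, a technique familiar from branching processes \cite{LPP}, and control the cost with the same counting argument. Theorem \ref{thm:poly} carries the Euclidean spiral of \cite{HP2} over to Carnot groups.

\section{Preliminary lemmas}

We write $|\pi|$ for the number of edges of a path $\pi$, and $|\pi|_\omega$ for the sum of their weights. The associated random metric is $d_\omega$. Balls $B(x,r)$ are closed and refer to $d$.

We begin with the two linear bounds. They are essentially Lemmas 2.3--2.5 of \cite{BT2}. The counting goes back to Kesten \cite{Ke}.

\begin{lem}\label{lem:count}
There exist $a\in(0,1)$ and $C\geq1$, depending only on $\Delta$, with the following properties. Call an edge \emph{heavy} if its weight is at least $a$, and call a self-avoiding path \emph{light} if fewer than half of its edges are heavy.
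\begin{enumerate}
\item The expected number of light paths with $n$ edges starting at a given vertex is at most $e^{-n}$.
\item If $t\geq1$ and $\pi$ is a self-avoiding path with $|\pi|\leq t$, then
\[P(|\pi|_\omega>Ct)\leq e^{-t}(\Delta+1)^{-t}.\]
\end{enumerate}
\end{lem}
\begin{proof}
An edge fails to be heavy with probability at most $a$, so the expectation in (1) is at most $\Delta^n2^na^{n/2}$. Since $\E e^{\omega(e)/2}=2$, the probability in (2) is at most $2^te^{-Ct/2}$.
\end{proof}

Put $c=a/2$. A self-avoiding path which is not light satisfies $|\pi|_\omega\geq c|\pi|$. In particular, a.s.\ $d_\omega$-balls are finite, and any two vertices are joined by an $\omega$-geodesic. This geodesic is a.s.\ unique, as the weights have a density.

Let $\mathcal E(z,r)$ be the event that
\begin{itemize}
\item every self-avoiding path $\pi$ from $z$ with $|\pi|\geq r$ satisfies $|\pi|_\omega\geq c|\pi|$;
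\item $d_\omega(z,x)\leq C\max\{d(z,x),r\}$ for every vertex $x$.
\end{itemize}
Since $|B(z,t)|\leq(\Delta+1)^t$, Lemma \ref{lem:count} gives $P(\mathcal E(z,r))\to1$ as $r\to\infty$.

The next lemma says that the fast infection only has to race against the \emph{unobstructed} slow one. For a real function $f$ on the vertices, let $F(u,f)$ be the set of endpoints of paths $\pi$ from $u$ such that
\begin{equation}\label{eq:ahead}
|\pi([0,k])|_\omega<\lambda f(\pi(k))\qquad\text{for all }0\leq k\leq|\pi|.
\end{equation}
For $f\geq0$, this set increases with $f$ and with $\lambda$.

\begin{lem}\label{lem:race}
Almost surely, the set of fast vertices is $F(u,d_\omega(o,\cdot))$, and the $\omega$-geodesic from $o$ to a slow vertex consists of slow vertices.
\end{lem}
\begin{proof}
Let $\tau(x)$ be the time at which $x$ is infected. Both infections cross an edge $e$ in time at most $\omega(e)$, so
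\begin{equation}\label{eq:tau}
\tau(x)\leq\min\{d_\omega(o,x),d_\omega(u,x)\}.
\end{equation}
If $x$ is slow, then $\tau(x)$ is the $\omega$-length of a path of slow vertices from $o$ to $x$. Hence $\tau(x)=d_\omega(o,x)$, and this path is the geodesic.

If $x$ is fast, then $\tau(x)=|\pi|_\omega/\lambda$, where $\pi$ is the self-avoiding path along which $x$ was infected from $u$. Almost surely no such number equals the $\omega$-length of a self-avoiding path from $o$ to $x$. So $x$ is fast if and only if $\tau(x)<d_\omega(o,x)$. Applying this to each vertex of $\pi$ shows that $\pi$ satisfies \eqref{eq:ahead}.

Conversely, if $\pi$ satisfies \eqref{eq:ahead}, then induction on $k$ shows that $\tau(\pi(k))\leq|\pi([0,k])|_\omega/\lambda$ and that $\pi(k)$ is fast.
\end{proof}

We now translate the presence or absence of cut points into statements about $X$. The link between cut points and divergence is due to Dru\c{t}u, Mozes and Sapir \cite{DMS}. We prove the two versions that we need.

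\begin{lem}\label{lem:gate}
Assume that $X$ is constricted. For all $\eps,K>0$ there exists $r_0$ with the following property. Whenever $r=d(y,z)\geq r_0$, there is a vertex $z'$ with
\[1.9\,r\leq d(y,z')\leq2.1\,r\]
such that every path with at most $Kr$ edges from $y$ to $B(z',r/2)$ meets $B(z,\eps r)$.
\end{lem}
\begin{proof}
Suppose that this fails for pairs $(y_n,z_n)$ with $r_n=d(y_n,z_n)\to\infty$. Consider an asymptotic cone at the scales $r_n$, based at $(z_n)$. It contains the limits $y$ and $z$, at distance $1$ from each other.

The cone is homogeneous and geodesic, and it has a cut point. So there is an integer $N$ such that every point $w$ separates some two points lying at distance $1/N$ from $w$. Put $w_{-1}=y$ and $w_0=z$. For $i\geq0$, choose $w_{i+1}$ at distance $1/N$ from $w_i$, and separated from $w_{i-1}$ by $w_i$.

We claim that $w_i$ separates $w_{i+1}$ from $y$. This is clear for $i=0$. If it holds for $i-1$, then $d(y,w_i)=d(y,w_{i-1})+1/N$. A geodesic from $y$ to $w_{i-1}$ therefore avoids $w_i$, and the claim follows for $i$.

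Hence $w_N$ is at distance $2$ from $y$ and $1$ from $z$, and $z$ separates $y$ from the ball of radius $1/2$ around $w_N$. Represent $w_N$ by vertices $z'_n$. By assumption, for almost all $n$ with respect to the ultrafilter, some path with at most $Kr_n$ edges joins $y_n$ to $B(z'_n,r_n/2)$ and avoids $B(z_n,\eps r_n)$. The ultralimit of these paths avoids $z$, a contradiction.
\end{proof}

\begin{lem}\label{lem:wide}
Assume that $X$ is not constricted. Then there exist $K\geq1$ and arbitrarily large integers $R$ such that any two vertices at distance $R$ from $o$ are joined by a path with at most $KR$ edges avoiding $B(o,R/K)$.
\end{lem}
\begin{proof}
Take a cone without cut points, at integer scales $R_n$. If the lemma is false, there are $K_n\to\infty$ and vertices $x_n,y_n$ at distance $R_n$ from $o$ for which the conclusion fails with $K=K_n$.

In the cone, the complement of the base point is open and connected, hence path connected. So the limits of $(x_n)$ and $(y_n)$ are joined by a path at distance at least $\rho>0$ from the base point. Choose finitely many points along this path, including its ends, with consecutive distances at most $\rho/2$. Represent them by sequences of vertices, and join consecutive vertices by geodesics. For almost all $n$ we get a path from $x_n$ to $y_n$ with $O(R_n)$ edges that avoids $B(o,\rho R_n/4)$. This contradicts $K_n\to\infty$.
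\end{proof}

\section{Proof of Theorem \ref{thm:all}}

Write $r=d(o,u)$.

\medskip
\noindent{\bf The constricted case.}
Fix $\lambda\geq1$, and set
\[\eps=\frac{c}{5C\lambda},\qquad K=\frac{3C\lambda}{c}.\]
Assume that $r$ is at least the number $r_0$ of Lemma \ref{lem:gate}. The event $\mathcal E(o,\eps r)\cap\mathcal E(u,\eps r)$ has probability tending to $1$. We show that both infections are unbounded on this event.

Let $y$ and $z_0$ be the two sources, in either order. Say that a vertex is of type $y$ if it carries the infection started at $y$. Such a vertex $x$ is the end of a self-avoiding path $\pi_x$ from $y$, made of vertices of type $y$, with $|\pi_x|_\omega\leq\lambda\tau(x)$. Consequently
\begin{equation}\label{eq:efficient}
c|\pi_x|\leq\lambda\tau(x)\qquad\text{if }d(y,x)\geq\eps r.
\end{equation}

Define $z_{j+1}$ inductively by applying Lemma \ref{lem:gate} to the pair $(y,z_j)$. Put $r_j=d(y,z_j)$, so that $r_j\geq1.9^jr$. We claim that no ball $B(z_j,\eps r_j)$, $j\geq 0$, contains a vertex of type $y$.

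Suppose that $x\in B(z_0,\eps r)$ is of type $y$. Then $|\pi_x|\geq d(y,x)\geq r/2$, while \eqref{eq:tau} gives $\tau(x)\leq d_\omega(z_0,x)\leq C\eps r$. By \eqref{eq:efficient} we get $cr/2\leq cr/5$, which is absurd.

Assume the claim for $j$, and suppose that $x\in B(z_{j+1},\eps r_{j+1})$ is of type $y$. Since $\eps\leq1/5$, we have $x\in B(z_{j+1},r_j/2)$ and $r_j\leq d(y,x)\leq3r_j$. So $\tau(x)\leq d_\omega(y,x)\leq3Cr_j$, and \eqref{eq:efficient} gives $|\pi_x|\leq Kr_j$. By the choice of $z_{j+1}$, the path $\pi_x$ meets $B(z_j,\eps r_j)$. This contradicts the induction hypothesis.

All the vertices $z_j$ therefore carry the infection started at $z_0$. Exchanging the two sources proves coexistence.

\medskip
\noindent{\bf The other case.}
Let $K$ be given by Lemma \ref{lem:wide}, and let $\lambda>CK(K+1)/c$.

By transitivity and local finiteness, there is a bi-infinite $d$-geodesic $\sigma$ with $\sigma(0)=u$. The triangle inequality forbids having both $d(o,\sigma(s))<s$ and $d(o,\sigma(-s'))<s'$ with $s,s'\geq0$. After reversing $\sigma$ if necessary, we thus have
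\[d(o,\sigma(s))\geq\max\{s,r-s\}\geq\max\{s,r/2\}\qquad(s\geq0).\]
Choose $R\geq Kr$ as in Lemma \ref{lem:wide}, and let $S$ be the sphere of radius $R$ around $o$. There is $s_0\in[0,R]$ with $\sigma(s_0)\in S$. For each $x\in S$, fix a self-avoiding path $\alpha_x$ from $\sigma(s_0)$ to $x$ that has at most $KR$ edges and avoids $B(o,R/K)$.

By Lemma \ref{lem:count}, with probability tending to $1$ as $r\to\infty$, the event $\mathcal E(o,r/2)$ holds and
\[|\sigma([0,s])|_\omega\leq C\max\{s,r/2\}\quad(s\geq0),\qquad|\alpha_x|_\omega\leq CKR\quad(x\in S).\]
Then $\sigma([0,s_0])$ satisfies \eqref{eq:ahead} with $f=d_\omega(o,\cdot)$, because $\lambda c>C$. So does its concatenation with any $\alpha_x$. Indeed, the total $\omega$-length is at most $C(K+1)R$, whereas $f\geq cR/K$ along $\alpha_x$.

By Lemma \ref{lem:race}, every vertex of $S$ is fast. The slow set is connected and contains $o$, so it is finite. \qed

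\section{Proof of Theorem \ref{thm:exp}}

We realize the weights in two layers. Let $p\in(0,1)$ be a small number, to be chosen below. Let $\eta(e)$ and $\zeta(e)$ be independent exponential variables of rates $1$ and $p$, and put
\[\omega(e)=(1+p)\min\{\eta(e),\zeta(e)\}.\]
Then $\omega$ has the required law. We will pick a geodesic for $\eta$, and use $\zeta$ to make it faster.

Let $\gamma_x$ be the $\eta$-geodesic from $o$ to $x$, and write $T(x)=d_\eta(o,x)$. These geodesics form a tree. In this section the words ``heavy'' and ``light'' refer to $\eta$. For $\theta>0$, define
\[g_\theta(x,y)=\E e^{-\theta d_\eta(x,y)},\qquad\chi(\theta)=\sum_yg_\theta(o,y),\qquad\theta_c=\inf\{\theta:\chi(\theta)<\infty\}.\]
These quantities do not depend on $p$, and they are unchanged if $\eta$ is replaced by $\omega$.

Let $\pi$ be a self-avoiding path from $o$ to $x$, and condition on the values of $\eta$ along $\pi$. The event that $\pi$ is an $\eta$-geodesic is increasing in the remaining values. By the Harris inequality, every non-negative decreasing function $h$ of these remaining values satisfies
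\begin{equation}\label{eq:harris}
\E\big[\one_{\{\gamma_x=\pi\}}\,h\ \big|\ \eta|_\pi\big]\leq P\big(\gamma_x=\pi\ \big|\ \eta|_\pi\big)\,\E h.
\end{equation}
We write $d_\eta^\pi$ and $d_\omega^\pi$ for the distances computed without the edges of $\pi$. The function $h_{\pi,v}=\sum_ye^{-\theta d^\pi_\eta(v,y)}$ is decreasing, and its mean is at most $\chi(\theta)$. Applying \eqref{eq:harris} to it on the events $\{\gamma_v=\pi\}$ gives
\begin{equation}\label{eq:cut}
\sum_x\E\big[e^{-\theta T(x)}\one_{\{v\in\gamma_x\}}H\big]\leq\chi(\theta)\,\E\big[e^{-\theta T(v)}H\big],
\end{equation}
for every non-negative function $H$ of the path $\gamma_v$ and of its $\eta$-weights.

\begin{lem}\label{lem:chi}
We have $0<\theta_c<\infty$, and $\chi(\theta)\to\infty$ as $\theta$ decreases to $\theta_c$.
\end{lem}
\begin{proof}
Jensen's inequality gives $g_\theta(o,y)\geq e^{-\theta d(o,y)}$, so exponential growth implies $\theta_c>0$. Put
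\[a_n(\theta)=\sum_x\E\big[e^{-\theta T(x)}\one_{\{|\gamma_x|=n\}}\big].\]
Summing over all paths gives $a_n(\theta)\leq(\Delta/(1+\theta))^n$, so $\theta_c<\infty$.

Suppose that $\chi(\theta)<\infty$. Apply \eqref{eq:cut} with $H=\one_{\{|\gamma_v|=n\}}$ and sum over $v$. We get $\sum_{k\geq n}a_k(\theta)\leq\chi(\theta)a_n(\theta)$, which forces these tail sums to decay exponentially in $n$. By H\"older's inequality,
\[a_n((1-s)\theta)\leq a_n(\theta)^{1-s}a_n(0)^s\leq a_n(\theta)^{1-s}\Delta^{sn}.\]
Hence $\chi((1-s)\theta)<\infty$ for small $s>0$. It follows that $\chi(\theta_c)=\infty$, and we conclude by monotone convergence.
\end{proof}

We now fix the parameters. Put
\[q=p^{2/3},\qquad\kappa=\frac{4q^2}{ap},\qquad c'=1-e^{-\theta_ca/2}.\]
Choose $p$ so small that
\begin{equation}\label{eq:p}
\kappa\leq\min\{1,c\theta_c/2\},\qquad28\,p\,\theta_c<c'q.
\end{equation}
Until the last paragraph of this section we take $\lambda=1+p$. Define
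\[\varphi(t)=1-q+\frac{q\,\one_{\{t\leq a/2\}}}{P(\zeta(e)\leq a/2)}.\]
Then $\E\varphi(\zeta(e))=1$. Since $P(\zeta(e)\leq a/2)\geq ap/4$, we also have $\E\varphi(\zeta(e))^2\leq1+\kappa$. Under the law with density $\varphi$, the event $\zeta(e)\leq a/2$ has probability at least $q$. For $\theta>\theta_c$, let
\[W_\theta=\frac1{\chi(\theta)}\sum_xe^{-\theta T(x)}\prod_{e\in\gamma_x}\varphi(\zeta(e)),\qquad\text{so that }\E W_\theta=1.\]
This is the density of the weights after a random geodesic has been selected and accelerated.

\begin{lem}\label{lem:second}
The variables $W_\theta$, $\theta>\theta_c$, are bounded in $L^2$.
\end{lem}
\begin{proof}
The edges shared by $\gamma_x$ and $\gamma_y$ are those of $\gamma_v$, where $v$ is their last common vertex. The remainder of $\gamma_y$ uses no edge of $\gamma_x$. Averaging first over $\zeta$, we obtain
\[\E W_\theta^2\leq\frac1{\chi(\theta)^2}\sum_x\E\Big[e^{-\theta T(x)}\sum_{v\in\gamma_x}(1+\kappa)^{|\gamma_v|}e^{-\theta T(v)}h_{\gamma_x,v}\Big].\]
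Using \eqref{eq:harris} and then \eqref{eq:cut}, we get
\[\E W_\theta^2\leq\sum_v\E\big[(1+\kappa)^{|\gamma_v|}e^{-2\theta T(v)}\big].\]
If $\gamma_v$ is not light, then $|\gamma_v|\leq T(v)/c$, and so $(1+\kappa)^{|\gamma_v|}\leq e^{\theta_cT(v)/2}$ by \eqref{eq:p}. These terms contribute at most $\chi(3\theta_c/2)$. By Lemma \ref{lem:count}, the light geodesics contribute at most $\sum_n(2/e)^n$.
\end{proof}

The next lemma shows that a distant fast infection is unlikely to catch the accelerated geodesic, even with a head start $t\geq0$. Let $A(u,t,n)$ be the event that $F(u,d_\omega(o,\cdot)+t)$ contains every vertex outside $B(o,n)$. Put $\beta=(1+p)\theta_c$.

\begin{lem}\label{lem:catch}
There is a function $\delta$, with $\delta(u)\to0$ as $d(o,u)\to\infty$, such that for all $u,t,n$ and all $\theta>\theta_c$,
\[\E\big[W_\theta\one_{A(u,t,n)}\big]\leq\frac{|B(o,n)|}{\chi(\theta)}+e^{\beta\lambda t}\delta(u).\]
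\end{lem}
\begin{proof}
In the sum defining $W_\theta$, the vertices $x\in B(o,n)$ contribute at most the first term. On $A(u,t,n)$, every other $x$ is the end of a path satisfying \eqref{eq:ahead} with $f=d_\omega(o,\cdot)+t$. Let $v$ be the first vertex of this path that lies on $\gamma_x$. Up to $v$, the path uses no edge of $\gamma_x$, so $d_\omega^{\gamma_x}(u,v)<\lambda(|\gamma_v|_\omega+t)$. Hence, for $x\notin B(o,n)$,
\[\one_{A(u,t,n)}\leq e^{\beta\lambda t}\sum_{v\in\gamma_x}e^{\beta\lambda|\gamma_v|_\omega}\,e^{-\beta d_\omega^{\gamma_x}(u,v)}.\]

We estimate the two factors on the event $\{\gamma_x=\pi\}$. Averaged over the values of $\zeta$ off $\pi$, the last factor is a decreasing function of the values of $\eta$ off $\pi$. By \eqref{eq:harris}, it can be replaced by $g_\beta(u,v)$.

For the other factor, put $b=\beta\lambda(1+p)=(1+p)^3\theta_c$. For every $s\geq0$,
\[\E\big[\varphi(\zeta(e))e^{b\min\{s,\zeta(e)\}}\big]\leq e^{bs}.\]
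If $s\geq a$, the same expectation is at most
\[e^{bs}\big(1-q+qe^{-ba/2}\big)\leq e^{bs-c'q}.\]
Let $N(v)$ be the number of heavy edges of $\gamma_v$. Averaging $e^{\beta\lambda|\gamma_v|_\omega}\prod_{e\in\pi}\varphi(\zeta(e))$ over the values of $\zeta$ on $\pi$ thus gives at most $e^{bT(v)-c'qN(v)}$.

Now apply \eqref{eq:cut}, and note that $b-\theta\leq7p\theta_c$. This proves the inequality of the lemma with
\[\delta(u)=\sum_vg_\beta(u,v)\psi(v),\qquad\psi(v)=\E\,e^{7p\theta_cT(v)-c'qN(v)}.\]

It remains to show that $\delta(u)\to0$. Let $D=d(o,v)$. Bounding $T(v)$ by the weight of a fixed path with $D$ edges gives
\[\E e^{14p\theta_cT(v)}\leq(1-14p\theta_c)^{-D}\leq e^{28p\theta_cD},\]
where we used that $14p\theta_c<1/2$ by \eqref{eq:p}. If $\gamma_v$ is not light, then $N(v)\geq D/2$. So Lemma \ref{lem:count} gives
\[\E e^{-2c'qN(v)}\leq e^{-c'qD}+2e^{-D}\leq3e^{-c'qD}.\]
By the Cauchy--Schwarz inequality and \eqref{eq:p}, $\psi$ is bounded and tends to $0$ at infinity. Finally, $\sum_vg_\beta(u,v)=\chi(\beta)$ is finite and independent of $u$. As $g_\beta$ is symmetric, $g_\beta(u,v)\to0$ for each fixed $v$. Hence $\delta(u)\to0$.
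\end{proof}

\noindent{\bf End of the proof of Theorem \ref{thm:exp}.}
By Lemma \ref{lem:second}, $W_\theta$ converges weakly in $L^2$ along some sequence decreasing to $\theta_c$. The limit $W$ is non-negative and has mean $1$.

Let $A_z(u,t)$ be the event that $F(u,d_\omega(z,\cdot)+t)$ has finite complement. In Lemma \ref{lem:catch}, let $\theta\to\theta_c$, using Lemma \ref{lem:chi}, and then let $n\to\infty$. This gives
\[\E\big[W\one_{A_o(u,t)}\big]\leq e^{\beta\lambda t}\delta(u).\]
The event $G_o=\{\E[W\mid\omega]>0\}$ has positive probability. For each vertex $z$, let $G_z$ be its image under some automorphism taking $o$ to $z$. The last inequality implies that for all fixed $z$ and $t$,
\begin{equation}\label{eq:G}
P\big(G_z\cap A_z(u,t)\big)\to0\qquad\text{as }d(o,u)\to\infty.
\end{equation}

Let $\eps>0$. Approximating $G_o$ by events that depend on finitely many edges shows that the covariance of $G_z$ and $G_{z'}$ tends to $0$ as $d(z,z')\to\infty$. By Chebyshev's inequality, there is a finite set $Z$ with $P(\bigcup_{z\in Z}G_z)\geq1-\eps$. Choose $t$ such that, with probability at least $1-\eps$, we have $d_\omega(o,z)\leq t$ for all $z\in Z$.

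On the latter event, $d_\omega(o,\cdot)\leq d_\omega(z,\cdot)+t$ for all $z\in Z$. If moreover the slow set is finite, then $A_z(u,t)$ holds for all $z\in Z$, by Lemma \ref{lem:race}. So \eqref{eq:G} yields
\[\limsup_{d(o,u)\to\infty}P(\text{the slow set is finite})\leq2\eps.\]

Thus for $\lambda=1+p$ the slow set is infinite with probability tending to $1$. By Lemma \ref{lem:race}, the slow set decreases with $\lambda$, so the same holds for all $\lambda\in[1,1+p]$. At $\lambda=1$ the two infections play symmetric roles, so the one started at $u$ is also infinite with probability tending to $1$. This set increases with $\lambda$. The theorem follows, with $\lambda_0=1+p$. \qed

\section{Proof of Theorem \ref{thm:poly}}

We use the shape theorem of Benjamini and Tessera, which we state for exponential weights.

\begin{thmm}[\cite{BT1}]
Let $X$ be a Cayley graph of a virtually nilpotent group, and let $L$ be the associated Carnot group. There is a left-invariant Carnot--Carath\'eodory (sub-Finsler) metric on $L$ such that a.s., as $t\to\infty$, the spaces $(X,d_\omega/t,o)$ converge to $(L,1)$ in the pointed Gromov--Hausdorff topology.
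\end{thmm}

Write $|x|$ for the distance from $1$ to $x\in L$. Let $x\mapsto\bar x$ be the projection to the abelianization of $L$. This is a normed space $V$, of dimension at least $2$ when the group is not virtually cyclic. We need the following standard facts.
\begin{itemize}
\item $L$ is proper and geodesic, and $\|\bar x\|\leq|x|$. A Lipschitz path in $V$ has a unique horizontal lift from any point above its origin, and this lift has the same length.
\item If two sequences of $1$-Lipschitz paths $[0,1]\to V$ start at $0$ and their uniform distance tends to $0$, then the same holds for their lifts from $1$.
\item $L$ has dilations $\delta_s$, which are automorphisms multiplying distances by $s$. So for fixed $z$, the distance from $x$ to $zx$ is $o(|x|)$ as $|x|\to\infty$. Indeed, this distance divided by $|x|$ is $|h^{-1}\delta_{1/|x|}(z)h|$ for some $h$ in the unit sphere.
\end{itemize}

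\begin{lem}\label{lem:carnot}
Let $\lambda>1$ and $u\in L\setminus\{1\}$, and let $\gamma$ be a geodesic ray from $1$. There is a path $\sigma$ from $u$ to a point of $\gamma$, parametrized by arc length, such that $s<\lambda|\sigma(s)|$ for all $s$.
\end{lem}
\begin{proof}
We first turn towards an arbitrary unit vector $w\in V$. Put $\eps=(\lambda-1)/2$. Starting from $\bar u$, move radially outwards for unit time, in any direction if $\bar u=0$. Let $\rho_1$ be the norm reached. Then follow $t\mapsto\rho_1e^t\xi(\eps t)$, where $\xi$ is a $1$-Lipschitz path on the unit sphere which reaches $w$ in bounded time and stays there. The length travelled is always at most $1+\eps$ times the current norm.

Stop at $\rho w$, where $\rho$ is independent of $w$ and so large that $(1+\eps)\rho<\lambda(\rho-1)$. Lift this path from $u$. The lift satisfies the inequality of the lemma. Its length $\ell$ and its endpoint $y$ satisfy
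\[\ell<\lambda(\rho-1),\qquad\bar y=\rho w,\qquad|y|\leq|u|+\lambda\rho.\]

Next we choose $w$. Take $M>1$ such that
\begin{equation}\label{eq:M}
\lambda\rho+t<\lambda(t-|u|-\lambda\rho)\qquad\text{for all }t\geq M.
\end{equation}
We claim that $\|\bar\gamma((k+1)M)-\bar\gamma(kM)\|\geq M-1$ for some integer $k\geq0$. (See \cite{HL} for finer statements of this kind.) If not, the piecewise linear path through the points $\bar\gamma(kM)$ has speed at most $1-1/M$, and it stays within $2M$ of $\bar\gamma$. Dilate both paths by $1/t$, and use the second fact above. At time $t$, the lift of the piecewise linear path is then within $o(t)$ of $\gamma(t)$. So $t=|\gamma(t)|\leq(1-1/M)t+o(t)$, which is absurd.

For such a $k$, put $\gamma'(t)=\gamma(kM)^{-1}\gamma(kM+t)$, and let $w$ be the direction of $\bar\gamma'(M)$. Let $\phi$ be a linear form of norm $1$ with $\phi(w)=1$. Since $\phi\circ\bar\gamma'$ is $1$-Lipschitz, $\phi(\bar\gamma'(t))\geq t-1$ for $0\leq t\leq M$.

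We continue our path from $y$ along $t\mapsto y\gamma'(t)$. For $t\leq M$,
\[\lambda|y\gamma'(t)|\geq\lambda\,\phi\big(\bar y+\bar\gamma'(t)\big)\geq\lambda(\rho+t-1)>\ell+t.\]
For $t\geq M$, we have $\lambda|y\gamma'(t)|\geq\lambda(t-|y|)>\ell+t$ by \eqref{eq:M}.

Finally, by the third fact, $y\gamma'(t)$ is at distance $o(t)$ from $\gamma(kM+t)$. Join these two points by a geodesic. Along it, both the length travelled and the distance from $1$ are $t+o(t)$. So the required inequality persists if $t$ is large.
\end{proof}

\noindent{\bf End of the proof of Theorem \ref{thm:poly}.}
Fix $\lambda>1$. We prove that a.s.\ the slow set is finite for all but finitely many choices of $u$.

By Lemma \ref{lem:count}, polynomial growth and the Borel--Cantelli lemma, a.s.\ the edges meeting the $d_\omega$-ball of radius $t$ around $o$ have weights $O(\log t)$. Fix $\omega$ for which this holds, together with the shape theorem and Lemma \ref{lem:race} for all $u$. Suppose that the slow set is infinite for a sequence of sources $u_n$ going to infinity. By Lemma \ref{lem:race} and K\"onig's lemma, for each $n$ it contains an $\omega$-geodesic ray $\gamma_n$ from $o$.

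Divide $d_\omega$ by $d_\omega(o,u_n)$. Along a subsequence, $u_n$ converges to a point $u\in L$ with $|u|=1$. The rescaled weights tend to $0$ on bounded sets, so we may also assume that $\gamma_n$ converges to a geodesic ray $\gamma$ from $1$.

Let $\sigma$ be given by Lemma \ref{lem:carnot}. By compactness there is $\eps>0$ such that $\lambda|\sigma(s)|-s\geq3\lambda\eps$ for all $s$. Subdivide the domain of $\sigma$ by points $s_0<\dots<s_m$ with mesh at most $\eps$. Choose vertices converging to the points $\sigma(s_i)$, taking $u_n$ as the first one and a vertex of $\gamma_n$ as the last one. Join consecutive vertices by $\omega$-geodesics.

On the piece that starts near $\sigma(s_i)$, the rescaled length travelled from $u_n$ is at most $s_i+\eps+o(1)$. The rescaled distance from $o$ is at least $|\sigma(s_i)|-\eps-o(1)$. So for large $n$ this path satisfies \eqref{eq:ahead} with $f=d_\omega(o,\cdot)$. By Lemma \ref{lem:race}, its endpoint is fast. This is impossible, since it lies on $\gamma_n$. \qed

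\section{Remarks and questions}

\begin{itemize}
\item (Intermediate growth) Theorem \ref{thm:all} applies to groups of intermediate growth. For those that are not constricted, we do not know what happens when $\lambda$ is close to $1$. Does the first Grigorchuk group have exclusion at every $\lambda>1$?

\item (A sharp threshold) In case (2) of the corollary, is there a single value of $\lambda$ with coexistence below it and exclusion above it? The product of a regular tree with $\Z$ is a natural first case.

\item (Fixed sources) Exclusion leaves room for coexistence with small positive probability, in which the fast infection survives while trapped by the slow one. The H\"aggstr\"om--Pemantle conjecture says that this never happens on $\Z^d$. Can it happen on a nilpotent group?

\item (Other weights) The proof of Theorem \ref{thm:all} uses only the two bounds of Lemma \ref{lem:count} and the absence of ties. It therefore applies to any non-atomic law with an exponential moment. The proof of Theorem \ref{thm:exp} uses that a minimum of independent exponential variables is exponential. We expect that this is not essential.
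\end{itemize}

\footnotesize
\begin{thebibliography}{DMS}

\bibitem[ADH]{ADH} A. Auffinger, M. Damron and J. Hanson. \emph{50 years of first-passage percolation.} University Lecture Series 68, Amer. Math. Soc., 2017.

\bibitem[B]{B} I. Benjamini. Survival of the weak in hyperbolic spaces, a remark on competition and geometry. \emph{Proc. Amer. Math. Soc.} 130 (2002).

\bibitem[BT1]{BT1} I. Benjamini and R. Tessera. First passage percolation on nilpotent Cayley graphs. \emph{Electron. J. Probab.} 20 (2015).

\bibitem[BT2]{BT2} I. Benjamini and R. Tessera. First passage percolation on a hyperbolic graph admits bi-infinite geodesics. \emph{Electron. Commun. Probab.} 22 (2017).

\bibitem[CS]{CS} E. Candellero and A. Stauffer. Coexistence of competing first passage percolation on hyperbolic graphs. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57 (2021).

\bibitem[DH1]{DH1} M. Deijfen and O. H\"aggstr\"om. Nonmonotonic coexistence regions for the two-type Richardson model on graphs. \emph{Electron. J. Probab.} 11 (2006).

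\bibitem[DH2]{DH2} M. Deijfen and O. H\"aggstr\"om. The pleasures and pains of studying the two-type Richardson model. In \emph{Analysis and stochastics of growth processes and interface models}, Oxford Univ. Press, 2008.

\bibitem[DMS]{DMS} C. Dru\c{t}u, S. Mozes and M. Sapir. Divergence in lattices in semisimple Lie groups and graphs of groups. \emph{Trans. Amer. Math. Soc.} 362 (2010).

\bibitem[DS]{DS} C. Dru\c{t}u and M. Sapir. Tree-graded spaces and asymptotic cones of groups. \emph{Topology} 44 (2005).

\bibitem[GM]{GM} O. Garet and R. Marchand. Coexistence in two-type first-passage percolation models. \emph{Ann. Appl. Probab.} 15 (2005).

\bibitem[HP1]{HP1} O. H\"aggstr\"om and R. Pemantle. First passage percolation and a model for competing spatial growth. \emph{J. Appl. Probab.} 35 (1998).

\bibitem[HP2]{HP2} O. H\"aggstr\"om and R. Pemantle. Absence of mutual unbounded growth for almost all parameter values in the two-type Richardson model. \emph{Stochastic Process. Appl.} 90 (2000).

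\bibitem[HL]{HL} E. Hakavuori and E. Le Donne. Blowups and blowdowns of geodesics in Carnot groups. \emph{J. Differential Geom.} 123 (2023).

\bibitem[Ho]{Ho} C. Hoffman. Coexistence for Richardson type competing spatial growth models. \emph{Ann. Appl. Probab.} 15 (2005).

\bibitem[Ke]{Ke} H. Kesten. Aspects of first passage percolation. In \emph{\'Ecole d'\'et\'e de probabilit\'es de Saint-Flour XIV}, Lecture Notes in Math. 1180, Springer, 1986.

\bibitem[LPP]{LPP} R. Lyons, R. Pemantle and Y. Peres. Conceptual proofs of $L\log L$ criteria for mean behavior of branching processes. \emph{Ann. Probab.} 23 (1995).

\end{thebibliography}

\end{document}
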